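\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,cite}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\def\d{\mathrm{d}}
\def\Cset{\mathbb{C}}
\def\Rset{\mathbb{R}}
\def\Zset{\mathbb{Z}}
\def\A{\mathscr{A}}
\def\B{\mathscr{B}}
\def\C{\mathscr{C}}
\def\M{\mathscr{M}}
\def\O{\mathscr{O}}
\def\R{\mathscr{R}}
\def\U{\mathscr{U}}
\def\V{\mathscr{V}}
\def\epsilon{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\numberwithin{equation}{section}

\begin{document}

\title[Nonintegrability of stationary vacuum spacetimes]
{Nonintegrability of particle and light motion in stationary vacuum
spacetimes other than Kerr}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carter showed that the geodesics of the Kerr metric are integrable, and it has
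been conjectured that no other stationary axisymmetric vacuum field of an
isolated body shares this property. We treat the question with no assumption of
axial symmetry, and for light as well as for massive particles. We prove that a
stationary, asymptotically flat vacuum spacetime of nonzero mass is Kerr near
infinity if its light rays are Liouville integrable with integrals polynomial in
the momenta, of any degree. The same holds for massive particles, and
integrability at a single energy suffices. The proof rescales the field near a
complex null geodesic through the point at infinity. This creates a small
parameter for any fixed spacetime, and the obstruction is a second-order
Melnikov integral along a closed loop in complex time.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the motion of free particles and light in a
stationary vacuum spacetime
\begin{equation}
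g=-f(\d t-\omega)^2+f^{-1}h\quad\text{on }\Rset\times\Sigma.
\label{eqn:g}
\end{equation}
Here $\Sigma$ is a connected three-manifold, and the function $f>0$, the
one-form $\omega$ and the Riemannian metric $h$ on $\Sigma$ are real-analytic.
Define the twist potential $\chi$ by $\d\omega=f^{-2}*_h\d\chi$, and put
$\xi=(1-f-i\chi)/(1+f+i\chi)$ and $\eta=\bar\xi$. The vacuum equations are
\begin{equation}
\Ric(h)=\frac{2\,\d\xi\,\d\eta}{(1-\xi\eta)^2},\qquad
(1-\xi\eta)\Delta_h\xi=-2\eta\langle\d\xi,\d\xi\rangle_h,
\label{eqn:vac}
\end{equation}
together with the equation obtained by exchanging $\xi$ and $\eta$. Geodesics of
rest mass $\mu\ge0$ and energy $E=-p_t$ project to the orbits of the Hamiltonian
system
\begin{equation}
H=\tfrac12(|\pi|_h^2-P)=0,\qquad
\text{with symplectic form }\d\pi_j\wedge\d x^j+\B,
\label{eqn:sys}
\end{equation}
where $\pi=p-E\omega$, $P=E^2f^{-2}-\mu^2f^{-1}$ and $\B=E\,\d\omega$. This
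system has three degrees of freedom. We call the level set $H=0$ the
\emph{shell}. Light rays correspond to $\mu=0$.

Carter \cite{C68} found that \eqref{eqn:sys} is integrable for the Kerr metric:
besides the angular momentum there is an integral quadratic in the momenta, that
is, a Killing tensor of rank two \cite{WP70}. Whether other fields have such an
integral matters for proposals to test the Kerr geometry by observing orbits.
Brink \cite{B08} suggested on numerical grounds that many stationary
axisymmetric vacuum fields have a quartic integral. Markakis \cite{M14} stated
the opposite conjecture, that integrability singles out the Kerr family, and
supported it by Newtonian results in degrees two and four.

The results in the literature restrict the metric, the degree, or the dependence
on a parameter. For the Zipoy--Voorhees metric with $\delta=2$, Kruglikov and
Matveev \cite{KM12} excluded additional integrals of degree at most six, and
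Maciejewski, Przybylska and Stachowiak \cite{MPS13} excluded meromorphic ones.
Vollmer \cite{V17} reached degree eleven for that metric and degree seven for
one Tomimatsu--Sato metric. For the static axisymmetric class, rank three was
treated in \cite{V15} and rank two recently in \cite{K26}. Baines \cite{B26}
characterized Kerr among stationary axisymmetric metrics by a Killing--Yano
tensor. Flanagan and Hinderer \cite{FH07} considered families of metrics near
Schwarzschild and integrals that depend smoothly on the parameter. All of these
works assume axial symmetry.

Here we allow any degree and assume no symmetry other than stationarity. We use
asymptotic flatness in the following form.
\begin{enumerate}
\item[\bf(AF)]
An end of $\Sigma$ can be completed by a point $o$, and there is a function
$\Omega$, positive on the end, such that $\Omega$, the metric
$\tilde h=\Omega^2h$ and $\tilde\xi=\Omega^{-1/2}\xi$ are analytic near $o$. At
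$o$ we have $\Omega=0$, $\d\Omega=0$ and $\tilde\nabla^2\Omega=2\tilde h$, and
the mass $m=\tilde\xi(o)$ is real and nonzero.
\end{enumerate}
By theorems of Beig and Simon \cite{BS81} and Kundu \cite{K81}, this holds for
every asymptotically flat stationary vacuum end of nonzero mass. See Appendix~A.

\begin{dfn}
\label{dfn:int}
A \emph{polynomial integral} of \eqref{eqn:sys} is a function on the shell that
is constant along orbits and is a polynomial in $\pi$ with smooth coefficients.
The system is \emph{polynomially integrable} if, over some nonempty open subset
of $\{P>0\}$, it has two functionally independent polynomial integrals whose
Poisson bracket vanishes on the shell.
\end{dfn}

The definition is local and refers to one value of $(E,\mu)$. For $\mu=0$, every
stationary conformal Killing tensor of $g$ gives a polynomial integral. Our
result is as follows.

\begin{thm}
\label{thm:main}
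Let \eqref{eqn:g} be a vacuum metric satisfying {\rm(AF)}. Suppose that
\eqref{eqn:sys} is polynomially integrable in one of the following cases:
\begin{enumerate}
\item[\rm(i)] $\mu>0$, for one energy $E$ with $E^2>\frac35\mu^2$ and
$E^2\ne\mu^2$;
\item[\rm(ii)] $\mu=0$ and $E\ne0$.
\end{enumerate}
Then near infinity $g$ is isometric to a Kerr metric of mass $m$.
\end{thm}

The Kerr family is taken here with arbitrary angular momentum and either sign of
$m$. The converse is Carter's result. Restricting to a generic shell, we see
that no other metric satisfying (AF) has two Killing tensors, of any ranks, that
are independent and in involution together with $g$ and $\partial_t$. In an
axisymmetric field the angular momentum serves as one of the two integrals.
Part~(ii) then says that, unless the field is Kerr, even its light rays have no
further polynomial integral invariant under the two symmetries.

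We prove (i) in Section~4 and (ii) in Section~5. The guiding idea is taken from
Yagasaki's work \cite{Y21} on the restricted three-body problem. He rescales
near a primary, so that a system with fixed masses becomes nearly integrable,
and then tests integrability by integrating the perturbation along a closed loop
in complex time. The latter step has its roots in \cite{Z82,M02}. We rescale
instead near a complex null geodesic through $o$ (Section~3). The first-order
loop integral vanishes in our problem, so in Section~2 we develop a second-order
test. It requires no hypothesis on how the integrals depend on the small
parameter.

Three further ingredients are borrowed. The complex null cone at $o$ was used to
study multipole expansions by B\"ackdahl and Herberthson \cite{BH06}, Friedrich
\cite{F07} and Ace\~na \cite{A09}. Our coordinates are a complex version of the
three-dimensional Bondi coordinates of \cite{ABS97}. Our scaling is that of
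Penrose's plane wave limit \cite{P76}.

\section{Determination of nonintegrability near straight lines}

In this section $(h,P,\B)$ in \eqref{eqn:sys} are complex and depend on a
parameter $\epsilon$. Let $\mathscr D\subset\Cset$ be a disc, and let
\[
\U=\{(U,s,\zeta)\mid U\in\mathscr D,\ \tfrac12<|s|<2,\ |\zeta|<1\},\qquad v=s^2.
\]
Our first assumption is the following.
\begin{enumerate}
\item[\bf(A1)]
The data $h_\epsilon,P_\epsilon,\B_\epsilon$ are holomorphic on $\U$ and in
$\epsilon$ near $0$, with $h_0=2\,\d U\d v+v^2\d\zeta^2$, $P_0=1$ and $\B_0=0$.
\end{enumerate}
The metric $h_0$ is flat, with linear coordinates $v$, $v\zeta$ and
$U-v\zeta^2/2$. For $\epsilon=0$ put $q=\pi_U$ and $L=\pi_\zeta$, and take $v$
as time. The Hamiltonian is then $H_0=-\pi_v=-(1-L^2/v^2)/(2q)$, and the orbits
are
\begin{equation}
U=x+\kappa V,\quad \zeta=z-\frac{L}{qv},\qquad\text{where}\quad
\kappa=\frac1{2q^2},\quad V=v+\frac{L^2}{v}.
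\label{eqn:lines}
\end{equation}
The constants $(x,q,z,L)$ are canonical coordinates, with $\{x,q\}=\{z,L\}=1$.
For $x\in\mathscr D$, $|z|<1$ and $|q|$ large, the orbit stays in $\U$ and
closes up as $s$ runs over the unit circle. These closed orbits take the place
of the resonant periodic orbits of \cite{Y21}.

Fix a base point with $s=1$, and let $\O$ be the ring of holomorphic germs there.
Let $D$ denote $\partial/\partial v$ at fixed $(x,q,z,L)$. Then
\begin{equation}
\R:=\Cset[x,q^{\pm1},z,L]=\{F\in\O[q^{\pm1},L]\mid DF=0\}.
\label{eqn:R}
\end{equation}
Indeed, if $DF=0$, then $q^nF$ is a polynomial integral for large $n$. It is
therefore a polynomial in the momenta of the Killing fields of $h_0$
(Appendix~B). Evaluation at $v=1$ shows that these momenta lie in $\R$.

The second assumption concerns the perturbation.
\begin{enumerate}
\item[\bf(A2)]
Put $q=\pi_U$ and $L=\pi_\zeta+\ell_\epsilon$, for a suitable holomorphic
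function $\ell_\epsilon=O(\epsilon)$ on $\U$. With $v$ as time, $(U,q,\zeta,L)$
obey Hamilton's equations for $H_0+\epsilon H_1+\epsilon^2H_2$, up to
$O(\epsilon^3)$ and up to a term of order $\epsilon^2$ that is odd in $s$. The
function $H_1$ is odd in $s$.
\end{enumerate}
We express $H_1$ and $H_2$ in $(x,q,z,L,s)$ by \eqref{eqn:lines}. The form
$H_1\d v$ has a single-valued primitive $G$ in $s$, since $H_1$ is odd. Define
\begin{equation}
S=-\frac1{2\pi i}\oint_{|s|=1}\bigl(H_2\,\d v+\tfrac12\{\d G,G\}\bigr).
\label{eqn:S}
\end{equation}
Consider families $F_\epsilon$, holomorphic at $\epsilon=0$, of germs of
polynomial integrals of degree at most $d$. Their values $F_0$ form a
finite-dimensional space $\V_d\subset\R$.

\begin{thm}
\label{thm:tool}
Under {\rm(A1)} and {\rm(A2)} the following hold.
\begin{enumerate}
\item[\rm(i)] For $F\in\V_d$ there is $B\in\O[q^{\pm1},L]$ with $DB=-\{F,H_1\}$.
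\item[\rm(ii)] If $F\in\V_d$, then $\{F,S\}\in\V_d$.
\item[\rm(iii)] Suppose that for each small $\epsilon\ne0$ there are two
independent germs of polynomial integrals in involution, of degree at most
$d_0$. Then some $\V_d$ contains two functionally independent elements in
involution.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Solve $H=0$ for $\pi_v$ as a power series in $\epsilon$. Its coefficients
lie in $\O[q^{\pm1},L]$. Hence $F_\epsilon=F+\epsilon B+O(\epsilon^2)$ with $B$
in this ring, and conservation at first order gives the equation.

(ii) Let $\Phi_\epsilon$ be the return map of the section $s=1$ along the unit
circle. Iterate the integral form of the equations of motion twice. The odd
terms integrate to zero, and we get
\[
F\circ\Phi_\epsilon=F+\epsilon^2\oint\{F,H_2\}\d v
+\epsilon^2\iint\{\{F,H_1(v)\},H_1(v')\}\d v'\d v+O(\epsilon^3),
\]
where $v'$ precedes $v$ on the loop. The part of the last integrand symmetric in
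$v,v'$ contributes nothing, since $\oint H_1\d v=0$. By the Jacobi identity the
antisymmetric part is $\frac12\{F,\{H_1(v),H_1(v')\}\}$. Thus
\[
F_\epsilon\circ\Phi_\epsilon-F_\epsilon=-2\pi i\epsilon^2\{F,S\}+O(\epsilon^3).
\]
By Lemma~\ref{lem:ft}, $F_\epsilon$ continues backwards around the circle to
another holomorphic family $F_\epsilon'$. On the section it equals
$F_\epsilon\circ\Phi_\epsilon$. An integral that vanishes on an open part of the
section is zero. So $(F_\epsilon'-F_\epsilon)/\epsilon^2$ is a holomorphic
family, with value $-2\pi i\{F,S\}$ at $\epsilon=0$.

(iii) The polynomials of degree at most $n$ in the two integrals form an
involutive space of dimension greater than $n^2/2$. Use the basis in
Lemma~\ref{lem:ft} to pass to a limit in the Grassmannian along a sequence
$\epsilon\to0$. This gives an involutive subspace of $\V_{nd_0}$ of the same
dimension. If any two of its elements were dependent, all would locally be
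functions of one of them. Restriction to a generic line in $(x,q,z,L)$-space
would then be injective. After multiplication by a fixed power of $q$, the
restrictions are polynomials of degree $O(n)$ in one variable. This is
impossible for large $n$.
\end{proof}

\section{Scaling at infinity}

We now bring \eqref{eqn:sys} into the form of Section~2 and compute $S$.
Dividing the momenta by the possibly imaginary number $\sqrt{E^2-\mu^2}$, we
assume from now on that $E^2-\mu^2=1$. In both cases of Theorem~\ref{thm:main},
\begin{equation}
E(2E^2-\mu^2)(5E^2-\mu^2)(5E^2-3\mu^2)\ne0.
\label{eqn:E}
\end{equation}
Put $\tilde\eta=\Omega^{-1/2}\eta$. Multiplying $\Omega$ by
$|\tilde\xi|^2/m^2$, we arrange that $\tilde\xi\tilde\eta=m^2$. We extend
$\Omega,\tilde h,\tilde\xi,\tilde\eta$ holomorphically to a complex neighborhood
of $o$.

The conformal transformation law and \eqref{eqn:vac} give
\begin{equation}
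\Omega\Ric(\tilde h)+\tilde\nabla^2\Omega
+\Bigl(\tilde\Delta\Omega-\frac{2|\d\Omega|^2}{\Omega}\Bigr)\tilde h
=\frac{(\tilde\xi\d\Omega+2\Omega\d\tilde\xi)(\tilde\eta\d\Omega+2\Omega\d\tilde\eta)}
{2(1-\Omega\tilde\xi\tilde\eta)^2}.
\label{eqn:conf}
\end{equation}
Hence $\psi=|\d\Omega|^2/(2\Omega)$ is holomorphic. On the cone
$\C=\{\Omega=0\}$ the trace of \eqref{eqn:conf} gives $\tilde\Delta\Omega=3\psi$,
so
\begin{equation}
\tilde\nabla^2\Omega=\psi\tilde h+\tfrac12\tilde\xi\tilde\eta\,\d\Omega^2
\quad\text{on }\C.
\label{eqn:hess}
\end{equation}
These identities hold for any choice of the conformal factor.

Let $\nu\ne0$ be a complex null vector at $o$. Choose a curve $\nu(\zeta)$ of
null vectors with $\nu(0)=\nu$ and $|\nu'(\zeta)|^2=1$. Along the null geodesic
$\exp(\tau\nu(\zeta))$, Eq.~\eqref{eqn:conf} is a regular second-order equation
for $\Omega$ with zero initial data, and $\Omega=0$ solves it. So $(\tau,\zeta)$
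are coordinates on $\C$ for small $\tau\ne0$. The Jacobi field $\partial_\zeta$
is orthogonal to $\partial_\tau$, and its length $j$ satisfies
\begin{equation}
j_{\tau\tau}+\rho j=0,\quad j=\tau+O(\tau^3),\qquad
\rho=\Ric(\tilde h)(\partial_\tau,\partial_\tau).
\label{eqn:jac}
\end{equation}
On $\C$ we have $\tilde\nabla\Omega=\varphi\,\partial_\tau$ for some $\varphi$.
Equation~\eqref{eqn:hess} gives $\varphi_\tau=\psi=\varphi j_\tau/j$, so
$\varphi=2j$. On each of these geodesics define
\begin{equation}
\d U=-\frac{\d\tau}{2j^2},\quad U=\frac1{2\tau}+O(\tau),\qquad
a=j^{1/2}\tilde\xi,\quad b=j^{1/2}\tilde\eta.
\label{eqn:ab}
\end{equation}
Let $\M$ be the field of meromorphic germs at $U=\infty$. Then
$a,b\in U^{1/2}\M$, and both are asymptotic to $m(2U)^{-1/2}$. Unless stated
otherwise we take $a,b$ at $\zeta=0$, and a prime denotes $\d/\d U$.

\begin{lem}
\label{lem:bondi}
Near a point of $\C$ with small $\tau\ne0$, the functions $U,\zeta$ extend to
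holomorphic coordinates $(U,w,\zeta)$ with $\C=\{w=0\}$ such that, for $v=1/w$,
\begin{equation}
h=e^{2\gamma}\d U(2\,\d v+Y\d U)+v^2(\d\zeta+W\d U)^2.
\label{eqn:bondi}
\end{equation}
The functions $\gamma$, $Y$, $W$, $w^{-1/2}\xi$ and $w^{-1/2}\eta$ are
holomorphic. The last two equal $a(U,\zeta)$ and $b(U,\zeta)$ on $\C$, and
$\gamma=-\frac14abw+O(w^2)$, $W=O(w^2)$.
\end{lem}

\begin{proof}
Through each point of $\C$ draw the null geodesic transverse to $\C$ and
orthogonal to the curve $U=\text{const}$. Extend $U$ and $\zeta$ as constants
along these geodesics. The surfaces $U=\text{const}$ are null, so the length
$|\partial_\zeta|$ is well defined. Put $w=\Omega/|\partial_\zeta|$ and
$\hat h=w^2h$. Then $\hat h_{ww}=\hat h_{w\zeta}=0$ and
$\hat h_{\zeta\zeta}=1$. This is \eqref{eqn:bondi}, with $\gamma$, $w^2Y$ and
$W$ holomorphic. The claims on $\xi$ and $\eta$ follow from \eqref{eqn:ab}.

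On $\C$ we have $\hat\nabla w=j\tilde\nabla\Omega=-\partial_U$. Hence
$\gamma=W=0$ there, and the Hessian of $w$ is given by the Christoffel symbols
$\hat\Gamma_{U,ik}$ of the first kind. Its $\zeta\zeta$, $w\zeta$ and $ww$
components are $0$, $W_w/2$ and $-2\gamma_w$. Now apply \eqref{eqn:hess} with
$w$ as conformal factor. It gives $\psi=0$, $W_w=0$ and $\gamma_w=-ab/4$ on
$\C$. Finally, $2w\psi=-e^{-2\gamma}w^2Y$ shows that $Y$ is holomorphic.
\end{proof}

We introduce the small parameter by the substitutions
\[
v\to\epsilon^{-2}v,\quad w^{1/2}\to\epsilon/s,\quad \zeta\to\epsilon\zeta,
\qquad h_\epsilon=\epsilon^2h,\quad \B_\epsilon=\epsilon\B.
\]
They preserve \eqref{eqn:vac} and, with $\pi$ multiplied by $\epsilon$, the
orbits of \eqref{eqn:sys}. By Lemma~\ref{lem:bondi}, with $Y_0(U)=Y(U,0,0)$,
\begin{equation}
\begin{split}
&h_\epsilon=h_0+\epsilon^2\Bigl(Y_0\,\d U^2-\frac{ab}{v}\d U\d v\Bigr)+O(\epsilon^3),\\
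&\xi=\frac{\epsilon a+\epsilon^2\zeta a_\zeta}{s}+O(\epsilon^3),\qquad
\eta=\frac{\epsilon b+\epsilon^2\zeta b_\zeta}{s}+O(\epsilon^3).
\end{split}
\label{eqn:exp}
\end{equation}
So (A1) holds. If \eqref{eqn:sys} is polynomially integrable, its two integrals
continue to the complex region just constructed, along a path avoiding $P=0$
(Lemma~\ref{lem:ft}). They remain independent and in involution. Thus the
hypothesis of Theorem~\ref{thm:tool}(iii) holds.

The Ricci tensor of \eqref{eqn:bondi}, linearized in $(\gamma,Y,W)$, has the
components
\begin{equation}
\begin{split}
&R_{vv}=\frac{2\gamma_v}{v},\qquad
R_{v\zeta}=\frac{(v^3W_v)_v}{2v}-\gamma_{v\zeta}+\frac{\gamma_\zeta}{v},\\
&R_{UU}=\frac{Y_U}{2v}+W_{U\zeta}-\frac{Y_{\zeta\zeta}}{2v^2},\qquad
R_{\zeta\zeta}=vY_v+(v^2W_\zeta)_v-2\gamma_{\zeta\zeta},\\
&R_{U\zeta}=-\frac{v^2W_{Uv}}2+\frac{Y_{v\zeta}}2-\frac{Y_\zeta}{2v}-\gamma_{U\zeta}.
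\end{split}
\label{eqn:lin}
\end{equation}
The $UU$ component of \eqref{eqn:vac} at order $\epsilon^2$ therefore gives
$Y_0'=4a'b'$.

Next we check (A2). We have
\[
f^{-1}=\frac{(1+\xi)(1+\eta)}{1-\xi\eta},\qquad
f^{-2}\d\chi=i\,\frac{(1+\eta)^2\d\xi-(1+\xi)^2\d\eta}{(1-\xi\eta)^2}.
\]
The terms $a_\zeta,b_\zeta$ in \eqref{eqn:exp} produce the odd term allowed in
(A2), and we omit them. Changing the sign of $\zeta$ if necessary, we take
$iv\,\d U\wedge\d v\wedge\d\zeta$ as the volume form of $h_0$. Then, up to
$O(\epsilon^3)$,
\begin{align*}
P_\epsilon&=1+\epsilon(E^2+1)\frac{a+b}{s}
+\epsilon^2\frac{E^2(a+b)^2+(4E^2-2\mu^2)ab}{v},\\
\B_\epsilon&=\d\ell_\epsilon\wedge\d\zeta,\qquad
\ell_\epsilon=E\bigl(\epsilon(a-b)s+2\epsilon^2\vartheta(U)\bigr),\qquad
\vartheta'=a'b-ab'.
\end{align*}
The shell is
\[
e^{-2\gamma}(2q\pi_v-\epsilon^2Y_0\pi_v^2)+(L-\ell_\epsilon)^2/v^2=P_\epsilon.
\]
Solving for $-\pi_v$, we obtain (A2) with
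\begin{equation}
\begin{split}
H_1\d v&=-\frac2q(a_1\d\sigma_1+a_2\d\sigma_2),\\
H_2&=-\frac1{2q}\Bigl[\bigl(6E^2+\tfrac32\bigr)\frac{ab}{v}+\frac{L^2ab}{2v^3}
+\frac{4EL\vartheta}{v^2}+\frac{\kappa Y_0}2\Bigl(1-\frac{L^2}{v^2}\Bigr)^2\Bigr],
\end{split}
\label{eqn:H12}
\end{equation}
where $\sigma_1=s-L/s$, $\sigma_2=s+L/s$ and
\begin{equation}
4a_1=(E+1)^2a+(E-1)^2b,\qquad 4a_2=(E-1)^2a+(E+1)^2b.
\label{eqn:a12}
\end{equation}
The map $(a,b)\mapsto(a_1,a_2)$ has determinant $E(2E^2-\mu^2)/2\ne0$. On the
orbits \eqref{eqn:lines} we have $U=x_n+\kappa\sigma_n^2$ for $n=1,2$, where
$x_1=x+2\lambda$, $x_2=x-2\lambda$ and $\lambda=\kappa L$.

\begin{lem}
\label{lem:S}
We have $S=q^{-1}\sum_{i\ge0}S_i(x)\lambda^i$ with $S_i\in\M$, and
\begin{align*}
S_0&=\tfrac32(5E^2-\mu^2)ab,\qquad S_1=4E(5E^2-3\mu^2)(a'b-ab'),\\
S_2&=2\mu^4(aa''-3a'^2+bb''-3b'^2)+C(a''b+ab'')+C'a'b'
\end{align*}
for some constants $C,C'$.
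\end{lem}

\begin{proof}
We expand all functions of $U=x+\kappa V$ about $x$. The variable $v$ goes twice
around the origin, so $H_2$ contributes to $qS$ the terms
\[
\bigl(6E^2+\tfrac32\bigr)ab+4E\lambda\vartheta'
+\lambda^2\bigl[\bigl(6E^2+\tfrac74\bigr)(ab)''-\tfrac12Y_0'\bigr]+O(\lambda^3).
\]
Take $G=G_1+G_2$ with
$G_n=-(2/q)\int_0^{\sigma_n}a_n(x_n+\kappa\sigma^2)\d\sigma$. The form
$\{\d G_n,G_n\}$ is holomorphic on a disc in $\sigma_n$, so it is exact. Hence
$\frac12\oint\{\d G,G\}=\oint\{\d G_1,G_2\}$. Let $I_{nk}$ be the odd primitive
of $V^k\d\sigma_n$. Then
\[
\{\d G_1,G_2\}=\frac{8}{q}\sum_{i,k\ge0}\frac{\kappa^{i+k+1}}{i!\,k!}
\bigl[(2i+1)a_1^{(i)}a_2^{(k+1)}-(2k+1)a_1^{(i+1)}a_2^{(k)}\bigr]I_{2k}\d I_{1i}.
\]
The residue of $I_{2k}\d I_{1i}$ at $s=0$ is a multiple of $L^{i+k+1}$. It
equals $2L$, $2L^2$ and $-2L^2$ for $(i,k)=(0,0)$, $(1,0)$ and $(0,1)$,
respectively. So the contribution to $qS$ is
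\[
16\lambda(a_1'a_2-a_1a_2')+16\lambda^2(a_1''a_2+a_1a_2''-6a_1'a_2')+O(\lambda^3).
\]
Adding the two contributions and using \eqref{eqn:a12} and $E^2-1=\mu^2$ gives
the formulas. The undifferentiated $\vartheta$ and $Y_0$ leave no residue. Thus
each $S_i$ is quadratic in $a,b$ and their derivatives, and lies in $\M$.
\end{proof}

\section{Timelike Case}

Assume that \eqref{eqn:sys} is polynomially integrable. The main step is the
following statement, which holds for $\mu=0$ as well.

\begin{prop}
\label{prop:ab}
For every null vector $\nu\ne0$ there are $c,c'\in\Cset$ and an integer $k\ge0$
such that
\begin{equation}
a=\frac{m}{\sqrt{2(U-c)}}\Bigl(\frac{U-c'}{U-c}\Bigr)^k,\qquad
b=\frac{m}{\sqrt{2(U-c')}}\Bigl(\frac{U-c}{U-c'}\Bigr)^k.
\label{eqn:abk}
\end{equation}
If $\mu\ne0$, then we can take $k=0$.
\end{prop}

We need some preparation. Call $F\in\R$ \emph{admissible} if it satisfies the
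conclusion of Theorem~\ref{thm:tool}(i). Let $X=\{\,\cdot\,,S\}$. Let $\A$ be
the set of $F\in\R$ such that $X^nF$ is admissible for all $n\ge0$ and vanishes
for large $n$. Since $H_1$ and $S$ do not depend on $z$, the set $\A$ is an
algebra that contains $L$ and is stable under $X$ and $\partial_z$.

Give $x,q,z,L$ the degrees $0,1,-1,2$, and give $U,\zeta,v$ the degrees
$0,-1,2$. Then $D$, $H_1$, $S$ and the bracket are homogeneous, and $X$ lowers
the degree by two. The Euler operator of this grading preserves admissibility,
so $\A$ is graded. Moreover, $X$ is nilpotent on each finite-dimensional
$X$-stable subspace of $\R$. By Theorem~\ref{thm:tool}, $\V_d\subset\A$ for all
$d$. Let $\A_0$ consist of the elements of $\A$ that do not depend on $z$.

\begin{lem}
\label{lem:A0}
We have $\A_0\ne\Cset[L]$.
\end{lem}

\begin{proof}
Suppose that $\A_0=\Cset[L]$. Then the leading coefficient in $z$ of every
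element of $\A$ lies in $\Cset[L]$. By Theorem~\ref{thm:tool}(iii),
$\A\ne\A_0$. Differentiating in $z$, we find $Z=K(L)z+\Theta(x,q,L)\in\A$ with
$K\ne0$. Induction on the degree in $z$ gives $\A\subset\Cset(L)[Z]$. Since
$\{Z,L\}=K\ne0$, any two elements of $\A$ in involution are dependent. This
contradicts Theorem~\ref{thm:tool}(iii).
\end{proof}

Consider a homogeneous series
\begin{equation}
K=L^nq^e\sum_{i\ge0}A_i(x)\lambda^i,\qquad A_i\in\M,\quad A_0\ne0.
\label{eqn:K}
\end{equation}
Since $S_0\ne0$, we can eliminate $q$ in favor of $S$ and write
\begin{equation}
K=L^n\sum_{i\ge0}C_i(x)L^iS^{2i-e},\qquad C_i\in\M,\quad C_0=A_0S_0^e.
\label{eqn:KS}
\end{equation}
In the variables $(x,S,L)$ we have $XK=S_q\,\partial_xK$. Let $\langle K\rangle$
be the coefficient of $1/x$ in $K/S_q$, expanded in these variables. This
average is linear over series in $(S,L)$, and $\langle XK\rangle=0$. Since
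\[
q=\frac{S_0}{S}+\frac{S_1}{2S_0^2}LS+O(L^2),
\]
we have
\begin{equation}
\langle1\rangle=-[S_0]_{-1}S^{-2}+O(L),\qquad
\langle S_L\rangle=-\tfrac12[S_1/S_0^2]_{-1}S+O(L),
\label{eqn:av}
\end{equation}
where $[\,\cdot\,]_{-1}$ is the coefficient of $1/x$. Note that
$[S_0]_{-1}\ne0$ because $m\ne0$.

\begin{lem}
\label{lem:K}
The operator $X$ vanishes on $\A_0$. If \eqref{eqn:K} belongs to $\A_0$, then
the $C_i$ are constants. In particular, $A_0$ is a constant multiple of
$(ab)^{-e}$ and is a polynomial of degree $e$. If moreover $K\notin\Cset[L]$,
then $e\ge1$.
\end{lem}

\begin{proof}
If $K$ is homogeneous and $X^2K=0$, then $XK$ is a series in $(S,L)$. So
$0=\langle XK\rangle=XK\cdot\langle1\rangle$, and $XK=0$. This proves the first
claim, and the $C_i$ are constant by \eqref{eqn:KS}. As $A_0$ is a polynomial
and $ab\sim m^2/(2x)$, we get $e=\deg A_0\ge0$. If $e=0$, then $K-A_0L^n$ must
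vanish, since otherwise its exponent $e$ would be negative.
\end{proof}

Fix a homogeneous $K\in\A_0\setminus\Cset[L]$ and put $A=A_0$. We now use that
$K$ is admissible.

\begin{lem}
\label{lem:first}
The functions $a$ and $b$ are linear combinations of the functions
$(U-c)^{-1/2-l}$, where $A(c)=0$ and $l\ge0$ is an integer.
\end{lem}

\begin{proof}
Let $DB=-\{K,H_1\}$. Then $\partial_zB\in\R$ by \eqref{eqn:R}. Subtracting an
element of $\R$, we may assume that $B$ does not depend on $\zeta$. Fix $L$ with
$L^2\ne0,1$ and use $V$ as time. Then $D$ becomes $\partial_V+\kappa\partial_U$,
and $H_1$ becomes $-\sum_na_n/(q\sigma_n)$, with $\sigma_1^2=V-2L$ and
$\sigma_2^2=V+2L$.

For each $n=1,2$ write $K=\sum_{r\le e}A_{nr}(x_n)q^r$. Here $r\equiv e$ mod
$2$, and $A_{ne}$ is a nonzero multiple of $A$. For a polynomial $T$ and a
function $\phi(U)$ we compute
\begin{align*}
-\Bigl\{T(x_n)q^r,\frac{\phi}{q\sigma_n}\Bigr\}
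&=\frac{q^{r-2}}{\sigma_n}\bigl[T'(x_n)(\phi+2\kappa\sigma_n^2\phi')+rT(x_n)\phi'\bigr]\\
&=rq^rT\phi\sigma_n^{-3}+2D\bigl(q^{r-2}T'\phi\sigma_n+rq^rT\phi\sigma_n^{-1}\bigr).
\end{align*}
Therefore
\begin{equation}
\sum_{n,r}rq^{r-e}A_{nr}(U-\kappa\sigma_n^2)\,a_n(U)\sigma_n^{-3}=D\tilde B,
\label{eqn:exact}
\end{equation}
where $\tilde B$ is a Laurent polynomial in $\kappa$ with coefficients
holomorphic in $(U,V)$. For large $N$ the map
\[
\sum_if_i\kappa^i\mapsto\sum_i(-\partial_V)^{N+i}\partial_U^{N-i}f_i
\]
annihilates $D\tilde B$. It sends the term $(n,r)$ of \eqref{eqn:exact} to a
function of $U$ times $\sigma_n^{r-e-3-2N}$. These odd powers of $\sigma_1$ and
$\sigma_2$ are linearly independent, so each term is annihilated. For $r=e$ this
reads
\[
\partial_U^{N-e}\mathscr La_n=0,\qquad\text{where}\quad
\mathscr L\phi=\sum_{i=0}^e\beta_i\,\partial_U^{e-i}(A^{(i)}\phi),
\]
with constants $\beta_i$ and $\beta_0\ne0$. Thus $\mathscr La_n$ is a
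polynomial. It also lies in $U^{1/2}\M$, so it vanishes.

Let $c$ be a root of $A$ of multiplicity greater than $l$, and let
$\phi=\partial_c^l(U-c)^{-1/2}$. Then
\[
A(x_n)\phi\sigma_n^{-3}
=D\Bigl(-\frac{2A(x_n)}{\sigma_n}\,\partial_c^l\frac{(U-c)^{1/2}}{x_n-c}\Bigr),
\]
and the expression in parentheses is a polynomial in $\kappa$. The same argument
gives $\mathscr L\phi=0$. We have found $e$ independent solutions of an equation
of order $e$. They span a space containing $a_1$ and $a_2$, and hence $a$ and
$b$.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{prop:ab}$]
By Lemma~\ref{lem:first}, $a$ and $b$ lie in the extension of $\Cset(U)$
generated by the $\sqrt{U-c}$ with $A(c)=0$. Its automorphisms change the signs
of these roots independently. Since $(ab)^e$ is rational, they send $ab$ to
$\pm ab$. So $S_0^2$ is rational. Comparing \eqref{eqn:K} with \eqref{eqn:KS},
we get
\[
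\frac{C_0}{A}\sum_iA_i\lambda^i
=\sum_iC_i(2\lambda S_0^2)^i
\Bigl(1+\lambda\frac{S_1}{S_0}+\lambda^2\frac{S_2}{S_0}+\cdots\Bigr)^{2i-e}.
\]
As $eC_0\ne0$, the coefficients of $\lambda$ and $\lambda^2$ show that $S_1/S_0$
and $S_2/S_0$ are rational.

By Lemma~\ref{lem:S} and \eqref{eqn:E}, $a'/a-b'/b$ is then rational, and so is
$a'/a+b'/b=-A'/(eA)$. Hence every automorphism multiplies $a$ and $b$ by
constants. It follows that only one root $c$ occurs in $a$, and only one root
$c'$ in $b$. Thus
\[
a=(U-c)^{-1/2-k}T_1(U),\qquad b=(U-c')^{-1/2-k'}T_2(U),
\]
where $T_1,T_2$ are polynomials of degrees $k,k'$ with $T_1(c)T_2(c')\ne0$.

By Lemma~\ref{lem:K}, $ab$ has no zero in $\Cset$. If $c=c'$, this gives
$k=k'=0$. If $c\ne c'$, then $T_1$ and $T_2$ must be multiples of $(U-c')^k$ and
$(U-c)^{k'}$, and $|k-k'|\le\frac12$. This proves \eqref{eqn:abk}.

Finally let $c\ne c'$. Then $a^2$ and $b^2$ are rational and $ab$ is not. Since
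$S_2/(ab)$ is rational, Lemma~\ref{lem:S} gives
\[
\mu^4(aa''-3a'^2+bb''-3b'^2)=0.
\]
At $U=c$ the function $b$ is holomorphic. The coefficient of $(U-c)^{-2k-3}$ in
$aa''-3a'^2$ is a nonzero multiple of $k(2k+1)$. So $k=0$ if $\mu\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:main}(i)}]
By Proposition~\ref{prop:ab}, Eq.~\eqref{eqn:abk} holds with $k=0$ for every
$\nu$. We use nothing else in this proof. Put $\beta=(c-c')/2$. From
\eqref{eqn:ab} and $\tilde\xi\tilde\eta=m^2$ we get $j=ab/m^2$ and
$\tilde\xi^2=m^2a/b$. Then
\[
\d\tau=-\frac{\d U}{2(U-c)(U-c')}.
\]
Integrating, and using \eqref{eqn:jac}, we find
\[
\tilde\xi=me^{\beta\tau},\qquad j=\frac{\sinh2\beta\tau}{2\beta},\qquad
\rho=-4\beta^2,
\]
where $j=\tau$ if $\beta=0$. In particular $\beta=(\d\log\tilde\xi)_o(\nu)$.
Since $|\tilde\xi|$ is constant on the real end, this equals
$i\langle\alpha,\nu\rangle$ for a real vector $\alpha$ independent of $\nu$.

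The recursion \eqref{eqn:rec} now has the solution
$Q_n=(2n-1)!!\,m\beta^ne^{\beta\tau}$. A symmetric trace-free tensor is
determined by its values on null vectors. So the multipole moments are those in
\eqref{eqn:kerr}, and Theorem~\ref{thm:BS} completes the proof.
\end{proof}

\section{Null Case}

Let $\mu=0$ and $E=1$. By the proof just given, it suffices to exclude
\eqref{eqn:abk} with $k\ge1$ and $c\ne c'$. Suppose that this occurs for some
$\nu$. We shall rescale a second time, near $U=c$, where $a$ is large and $b$ is
small. The limit is an exactly solvable field, for which we can use all orders
in $\epsilon$.

Apply Proposition~\ref{prop:ab} to each $\nu(\zeta)$. Some value of $k$ occurs
for uncountably many $\zeta$. For this $k$, the coefficients of $U^{-3/2}$ in
$a$ and $b$ determine $c$ and $c'$ linearly. By the identity theorem,
\eqref{eqn:abk} holds for all small $\zeta$ with this $k$ and with holomorphic
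$c(\zeta),c'(\zeta)$. Comparison at $\zeta=0$ shows that it is the original $k$.
We translate $U$ so that $c(0)=0$.

\begin{lem}
\label{lem:F0}
Some $\V_d$ has an element $F_0$ that contains a monomial $L^nx^{e/2}q^e$ with
$e\ge1$.
\end{lem}

\begin{proof}
We first show that $\A=\A_0$. Otherwise $\A$ contains a homogeneous element
$K'z+\Theta(x,q,L)$ with $0\ne K'\in\A_0$. Its image under $X$ is
$K=K'S_L+X\Theta\in\A_0$. Averaging gives
$K\langle1\rangle=K'\langle S_L\rangle$. By \eqref{eqn:abk}, $S_1$ is a nonzero
multiple of $S_0^3$, so both leading terms in \eqref{eqn:av} are nonzero. Hence
$K\ne0$, and the exponents $e$ of $K$ and $K'$ differ by three. By
Lemma~\ref{lem:K}, $(ab)^3$ is rational, which is false.

By Theorem~\ref{thm:tool}(iii), some $\V_d$ contains $F_0\notin\Cset[L]$. Apply
Lemma~\ref{lem:K} to a homogeneous component of $F_0$ outside $\Cset[L]$. Its
coefficient $A_0$ is a nonzero multiple of $(x(x-c'))^{e/2}$ with $e\ge1$.
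\end{proof}

Let $F_\epsilon=\sum_n\epsilon^nF_n$ be a holomorphic family of integrals
through this $F_0$. We carry out the second scaling on power series in
$\epsilon$, by assigning the following \emph{weights}:
\[
\begin{array}{c|ccccccc}
&U&\zeta&s&\epsilon&\pi_U&\pi_v&\pi_\zeta\\\hline
\text{weight}&1&1/2&0&k+1/2&-1/2&1/2&0
\end{array}
\]
Then $x$ and $z$ have weights $1$ and $1/2$. Let $\mathscr E$ be the ring of
polynomials in $\zeta$, $s^{\pm1}$, $\log s$ and $\log U$ whose coefficients are
meromorphic germs in $U^{1/2}$ at $U=0$. Logarithms have weight zero. This ring
is closed under differentiation and integration in each variable.

From now on $\gamma,Y,W$ denote the coefficients of $h_\epsilon$ in the form
\eqref{eqn:bondi}. Equations \eqref{eqn:vac} and \eqref{eqn:sys} are covariant
under $(U,\zeta)\to(\delta U,\delta^{1/2}\zeta)$ combined with a constant
rescaling of $h$. They are therefore weighted homogeneous when
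$\xi,\eta,\gamma,Y,W$ are given the \emph{normal weights} $0,0,0,-1,-\frac12$.

Let $a_*=\mathrm{const}\cdot U^{-k-1/2}$ be the leading term of $a$ at $U=0$.
The fields
\begin{equation}
h=h_0,\qquad\xi=\epsilon a_*/s,\qquad\eta=0
\label{eqn:sd}
\end{equation}
have normal weights. They solve \eqref{eqn:vac} exactly, because
\begin{equation}
\Delta_{h_0}\bigl(\phi(U,\zeta)v^{-l-1/2}\bigr)
=-2l\phi_Uv^{-l-3/2}+\phi_{\zeta\zeta}v^{-l-5/2}.
\label{eqn:lap}
\end{equation}

\begin{lem}
\label{lem:weights}
The Taylor coefficients in $\epsilon$ of $\xi,\eta,\gamma,Y,W$ continue, along a
fixed path from $\mathscr D$ towards $U=0$ that avoids $c'$, to elements of
$\mathscr E$. Each of these fields differs from its value in \eqref{eqn:sd} by
terms of more than normal weight.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:bondi}, each Taylor coefficient is a polynomial in $\zeta$ and
$1/s$. The powers of $v$ that occur are $v^{-l-1/2}$ with $l\ge0$ in $\xi$ and
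$\eta$, and $v^{-l}$ with $l\ge1$, $l\ge0$ and $l\ge2$ in $\gamma$, $Y$ and $W$,
respectively.

The terms with $l=0$ in $\xi$ and $\eta$ are given by \eqref{eqn:abk}. Those in
$\eta$ have positive weight, as $b$ is holomorphic near $(U,\zeta)=(0,0)$. The
term $\epsilon^{i+1}\zeta^i\partial_\zeta^ia/s$ in $\xi$ has weight at least
$ik$. Since $k\ge1$, the only term of weight zero is $\epsilon a_*/s$.

For the remaining terms we use induction on the order $n$ in $\epsilon$. At
order $n$, Eq.~\eqref{eqn:vac} equates the linear expressions \eqref{eqn:lin}
and \eqref{eqn:lap} to sources built from lower orders. This system is
triangular:
\begin{itemize}
\item $R_{vv}$ determines $\gamma$;
\item $R_{v\zeta}$ determines the terms of $W$ with $l\ge3$;
\item the coefficients of $1/v$ in $R_{UU}$ and $R_{U\zeta}$ determine the
$U$-derivatives of the term $l=0$ of $Y$ and of the term $l=2$ of $W$;
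\item $R_{\zeta\zeta}$ determines the terms of $Y$ with $l\ge1$;
\item Eq.~\eqref{eqn:lap} determines, in turn, the $U$-derivatives of the terms
of $\xi$ and $\eta$ with $l\ge1$.
\end{itemize}
So the coefficients continue to elements of $\mathscr E$. It also follows that
solutions with zero sources, and with no $l=0$ terms in $\xi,\eta$, are
polynomials in $U$ and $\zeta$.

Subtract the exact solution \eqref{eqn:sd}. By the induction hypothesis and
homogeneity, the part of the difference at order $n$ that has at most normal
weight is a solution of the kind just described. It is thus $\epsilon^n$ times a
polynomial in $U$ and $\zeta$, which has positive weight. Hence it is zero.
\end{proof}

\begin{lem}
\label{lem:Fstar}
For some $L\ne0$, the system \eqref{eqn:sys} for the fields \eqref{eqn:sd},
restricted to this value of $L$, has a formal integral
$F^*=\sum_{n\ge0}\epsilon^nF_n^*$ with the following properties. It is weighted
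homogeneous, independent of $\zeta$, and of degree at most $d$ in the momenta.
Moreover, $F_0^*\in\Cset[x_1,q^{\pm1}]$ contains a monomial $x_1^iq^e$ with
$e\ge1$ and $2i\le e$.
\end{lem}

\begin{proof}
We represent polynomials on the shell by the monomials in $\pi$ not divisible by
$\pi_U\pi_v$. The coefficient $F_n$ satisfies the conservation equation for
$h_0$, with a source built from $F_0,\dots,F_{n-1}$ and the fields. In linear
coordinates this equation expresses all derivatives of order $d+1$ of the
coefficients of $F_n$ through derivatives of the source (Appendix~B). By
Lemma~\ref{lem:weights} and induction, these coefficients continue to elements
of $\mathscr E$.

An unperturbed integral of degree at most $d$ has coefficients polynomial in
$U$, $\zeta$ and $v^{\pm1}$. So its terms have weight at least $-d/2$. The same
bound holds for every $\epsilon^nF_n$ by induction, since a component of smaller
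weight would satisfy the equation without source. Therefore $F_\epsilon$ has a
component $F^*$ of lowest weight. This weight is at most zero by
Lemma~\ref{lem:F0}. By Lemma~\ref{lem:weights}, $F^*$ is a formal integral for
\eqref{eqn:sd}.

The derivatives $\partial_\zeta^nF^*$ are formal integrals too. They vanish for
large $n$, because their weights decrease while their leading terms in
$\epsilon$ obey the above bound. Replace $F^*$ by the last nonzero one and
divide by a power of $\epsilon$, so that $F_0^*\ne0$. By \eqref{eqn:R},
$F_0^*\in\Cset[x_1,q^{\pm1},L]$.

If the weight is now negative, then all monomials of $F_0^*$ have $0\le2i<e$. If
it is zero, then $F_0^*$ is the part of $F_0$ of weight zero. By
Lemma~\ref{lem:F0}, its highest power of $q$ has $e=2i\ge1$. In either case a
generic value of $L$ will do.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:main}(ii)}]
For \eqref{eqn:sd} we have exactly $P=(1+\xi)^2$ and
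$\pi_\zeta=L-\epsilon a_*s$. So the shell is
\[
2q\pi_v=\Bigl(1+\frac Lv\Bigr)\Bigl(1-\frac Lv+\frac{2\epsilon a_*}{s}\Bigr).
\]
Use the coordinate $\sigma=\sigma_1$ and its momentum $p=\pi_v\,\d v/\d\sigma$,
and absorb a constant into $\epsilon$. The shell and the equations of motion
become
\begin{equation}
qp=\sigma+\epsilon U^{-k-1/2},\qquad\dot U=p,\quad\dot\sigma=q,\quad\dot p=1.
\label{eqn:lie}
\end{equation}
This system has the two integrals
\[
u=U-\frac{p^2}2,\qquad y=\frac\sigma p+\epsilon J,\quad\text{where}\quad
J=\frac{2^k}{(2k-1)!!\,p}\,\partial_c^k\frac{(U-c)^{1/2}}{u-c}\Big|_{c=0}.
\]
For $\epsilon=0$ they reduce to $x_1$ and $q$.

Expand $F^*$ in $\epsilon$ at fixed $(U,\sigma,p)$. Each coefficient is a
Laurent polynomial in $p$ with no power below $p^{-d}$. By induction,
\[
F^*=\sum_n\epsilon^n\Psi_n(u,y),\qquad\Psi_n\in\Cset[u^{\pm1},y^{\pm1}].
\]
Indeed, after the lower terms have been subtracted, the coefficient of
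$\epsilon^n$ is an unperturbed integral. Multiplied by a power of $u$, it is a
polynomial integral of the flat metric $\d U\,\d(\sigma^2)$. It is then a
polynomial in $q$, $1/q$ and $uq$.

We now keep only the part of $F^*$ that is homogeneous of degree $e$ in
$(\sigma,\epsilon)$, with $i$ and $e$ as in Lemma~\ref{lem:Fstar}. It has the
same properties. The two homogeneities give
\begin{equation}
F^*=u^iy^e\sum_{n\ge0}\phi_n\Bigl(\frac{\epsilon}{u^{k+1}y}\Bigr)^n
=\sum_{n\ge0}\epsilon^n\sigma^{e-n}f_n(U,p),\qquad
\phi_n\in\Cset,\quad\phi_0\ne0.
\label{eqn:Fstar}
\end{equation}
As $p\to\infty$ we have $u\sim-p^2/2$ and $J=O(p^{-3})$. So
$f_n=O(p^{2i-e-2n})$, and hence $f_n=0$ for large $n$. Let $N$ be the last index
with $f_N\ne0$. By \eqref{eqn:lie}, the coefficient of $\epsilon^{N+1}$ in the
time derivative of $F^*$ is
\[
(e-N)\sigma^{e-N-1}f_NU^{-k-1/2}/p.
\]
Thus $N=e$. So $F^*$ is a polynomial in $\sigma$, and therefore in $y$, and
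\eqref{eqn:Fstar} factors as
\[
F^*=\phi_0\,u^i\prod_{n=1}^e\bigl(y-\epsilon r_nu^{-k-1}\bigr),\qquad r_n\in\Cset.
\]

Fix generic $U,\sigma,\epsilon$ and regard this as a function of $p$. The
function $u$ has simple zeros at $p=\pm\sqrt{2U}$. At these two points
$u^{k+1}y$ takes nonzero values of opposite sign. So each of the $e$ factors has
a pole of order $k+1$ at one of the points at least. No factor vanishes at
either point, since $\sigma$ is generic. But $F^*$ is a Laurent polynomial in
$p$, so it is regular at both points. Therefore $2i\ge(k+1)e$. This contradicts
$2i\le e$, $e\ge1$ and $k\ge1$.

Hence \eqref{eqn:abk} holds with $k=0$ for every $\nu$, and the proof of
part~(i) shows that $g$ is Kerr near infinity.
\end{proof}

\begin{rmk}\
\begin{enumerate}
\item[\rm(i)]
The bound $E^2>\frac35\mu^2$ was used only through \eqref{eqn:E}. So
Theorem~{\rm\ref{thm:main}(i)} holds whenever
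$E^2/\mu^2\notin\{0,\frac15,\frac12,\frac35,1\}$.
\item[\rm(ii)]
We make no claim about these five values, about fields of zero mass, or about
integrals that are not polynomial in the momenta.
\end{enumerate}
\end{rmk}

\appendix

\section{Multipole moments}

We collect the facts on multipole moments used above. Up to sign conventions,
Hansen's complex potential \cite{H74} is $\xi/(1-\xi\eta)$. Put
$\mathsf Q_0=\tilde\xi/(1-\Omega\tilde\xi\tilde\eta)$. This function is analytic
at $o$ exactly when $\tilde\xi$ is, so (AF) is the analyticity statement of
\cite{BS81,K81}. Let $\mathsf Q_{n+1}$ be the symmetric trace-free part of
\[
\tilde\nabla\mathsf Q_n-\tfrac12n(2n-1)\Ric(\tilde h)\otimes\mathsf Q_{n-1}.
\]
The \emph{multipole moments} are the tensors $\mathsf Q_n(o)$. When
$|\tilde\xi|$ is constant the mass dipole vanishes, so they are taken about the
center of mass.

The tangent $\partial_\tau$ of a null geodesic from $o$ is null and parallel,
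and $\Omega=0$ along this geodesic. Hence the functions
$Q_n=\mathsf Q_n(\partial_\tau,\dots,\partial_\tau)$ satisfy
\begin{equation}
Q_0=\tilde\xi,\qquad
Q_{n+1}=\frac{\d Q_n}{\d\tau}-\tfrac12n(2n-1)\rho\,Q_{n-1}.
\label{eqn:rec}
\end{equation}
A reduction of this kind appears in \cite{BH06}.

\begin{thm}[Beig and Simon \cite{BS81}, Kundu \cite{K81}]
\label{thm:BS}
Two stationary vacuum metrics satisfying {\rm(AF)}, whose multipole moments
correspond under a linear isometry of the tangent spaces at $o$, are isometric
near infinity.
\end{thm}

For an axisymmetric field, the scalar moments are the components of
$\mathsf Q_n(o)/n!$ along the axis. For the Kerr metric with specific angular
momentum vector $\alpha$ they are $m(i|\alpha|)^n$ \cite{H74}. Equivalently,
\begin{equation}
\mathsf Q_n(o)=(2n-1)!!\,m\,i^n\cdot
\bigl(\text{trace-free part of }\alpha^{\otimes n}\bigr).
\label{eqn:kerr}
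\end{equation}

\section{Polynomial integrals}

A Killing tensor of rank $d$ of a flat metric is a polynomial of degree $d$ in
the Killing fields \cite{T86}. Its components in linear coordinates are thus
polynomials of degree at most $d$. The same statements hold for polynomial
integrals on the shell $|\pi|^2=1$. To see this, separate the even and odd parts
and make them homogeneous with powers of $|\pi|^2$.

For general data we use the following form of the standard prolongation
argument.

\begin{lem}
\label{lem:ft}
Let $h,P,\B$ in \eqref{eqn:sys} be analytic, with $P\ne0$. Then polynomial
integrals are analytic, and their germs continue along every path in a complex
domain where the data are holomorphic, $h$ is nondegenerate and $P\ne0$.

Suppose that the data also depend holomorphically on $\epsilon$ near $0$. Then
continuation preserves holomorphic dependence on $\epsilon$. Moreover, there are
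finitely many holomorphic families of germs of integrals of degree at most $d$
that are linearly independent at $\epsilon=0$ and form a basis of all such germs
for each small $\epsilon\ne0$.
\end{lem}

\begin{proof}
Conservation is a linear first-order system for the coefficients of $F$, with
principal part $\pi^j\partial_jF$. Differentiate it $d$ times. At each point,
the kernel of the resulting linear map on the derivatives of order $d+1$
consists of integrals of a flat metric whose coefficients are homogeneous of
degree $d+1$. By the facts above, this kernel is zero. So the $d$-jet $Z$ of $F$
locally satisfies $\d Z=\Gamma Z$, where $\Gamma$ is analytic in the point and
in $\epsilon$. Integration along rays gives analyticity and continuation, and
the conservation law persists by the identity theorem.

The initial values $Z$ that give integrals are cut out by linear equations whose
coefficients are holomorphic on a fixed disc in $\epsilon$. Their solutions over
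the discrete valuation ring $\Cset\{\epsilon\}$ form a direct summand of a free
module. The equations have their generic rank for all small $\epsilon\ne0$.
Hence a basis of this summand has the required properties.
\end{proof}

\end{document}
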